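\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.45cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\rhobar}{\overline{\rho}}
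\newcommand{\uy}{\underline{y}}
\newcommand{\uz}{\underline{z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\nU}{\mathrm{U}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Ig}{\mathrm{Ig}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{$L$-packets in the mod $p$ cohomology of unitary groups of rank 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $K$ a finite extension of $\Q_p$. We show that the smooth mod $p$ representations of $\nU_{1,1}(K)$ and $\SL_2(K)$ found in Hecke eigenspaces break up into $L$-packets. More precisely, when the local Galois representation is irreducible, we make the centralizer in $\SL_2(\overline{\mathbb{F}}_p)$ of its projectivization act on the eigenspace, with $-1$ acting by $(-1)^{[K:\Q_p]}$. This needs no genericity assumption, and $K$ may be ramified. We deduce a prediction of Kozio\l{} and Morra: the representation of $\nU_{1,1}(K)$ attached to a sufficiently generic parameter of niveau 2 is the direct sum of two conjugate irreducible supersingular representations. The proof uses the Igusa stack to compute the twisted Jacquet modules of the cohomology of a Shimura curve.
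\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and main results}

Let $p$ be an odd prime, $K$ a finite extension of $\Q_p$ of degree $d$, and $k=\overline{\mathbb{F}}_p$. For groups other than $\GL_n$, a classical Langlands parameter corresponds to a packet of representations, indexed by representations of its centralizer \cite{LL}. Packets also appear in the mod $p$ and $p$-adic representation theory of $\SL_2(\Q_p)$ and $\nU_{1,1}(\Q_p)$ \cite{Abd,Koz,BS}, where they are obtained from the classification for $\GL_2(\Q_p)$.

When $K\neq\Q_p$ there is no such classification, and one works with Hecke eigenspaces in mod $p$ cohomology. Their dimension and length are now understood in many cases \cite{BHHMS1,HW,BHHMS2,BHHMS4}. It has been much harder to construct maps between them; \cite{local} gives an account of the difficulties. To split an eigenspace into a packet, one needs such a map.

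The question was raised for unitary groups by Kozio\l{} and Morra \cite{KM}, in the following setting. Let $F/F^+$ be a CM extension unramified at all finite places, such that the places of $F^+$ above $p$ are unramified over $\Q$ and inert in $F$. Fix one of them, $v$, and put $K=F^+_v$. Let $\mathbb{G}$ be the definite unitary group of rank 2 which is quasi-split at all finite places. Let $\rbar$ be a modular $L$-parameter for $\mathbb{G}$, unramified outside $p$, tame and $12$-generic above $p$, and satisfying the large image conditions of \cite[Thm.~1.1]{KM}. The $\rbar$-eigenspace in the mod $p$ automorphic forms on $\mathbb{G}$ is an admissible representation $\pi(\rbar)$ of $\nU_{1,1}(K)$, and it is shown in \cite{KM} to have Gelfand--Kirillov dimension $d$. We say that $\rbar$ has \emph{niveau $2$} at $v$ if its local projective representation is irreducible. In that case \cite[\S1.2]{KM} predicts that $\pi(\rbar)$ is a sum of two conjugate irreducible supersingular representations. Our first result confirms this.

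\begin{thm}\label{thmA}
In the above setting, suppose that $\rbar$ has niveau $2$ at $v$, and extend coefficients to $k$.
\begin{enumerate}
\item We have $\pi(\rbar)=\pi^+\oplus\pi^-$, where $\pi^-$ is isomorphic to the conjugate of $\pi^+$ by $\diag(1,p)\in\GU_{1,1}(K)$.
\item If $\rbar$ is $\max\{14,2d+3\}$-generic at $v$, then $\pi^+$ and $\pi^-$ are irreducible, supersingular and non-isomorphic.
\end{enumerate}
\end{thm}

The genericity in (2) is stronger than that of \cite{KM}. It is needed only to quote the irreducibility theorem of \cite{BHHMS2}. Part (1) needs no genericity at all (Theorem \ref{thm:unitary}), and comes from a general statement about $\GL_2$.

Let $F^+$ now be any totally real field with a place $v$ such that $F^+_v=K$. Let $B$ be a quaternion division algebra over $F^+$ which is split at $v$ and at no more than one infinite place. To a modular representation $\rbar_B:\Gamma_{F^+}\to\GL_2(k)$, and to any level and weight away from $v$, is attached an admissible representation $\pi_B$ of $\GL_2(K)$ (Subsection \ref{sub:eigen}). Put $\rhobar=\rbar_B|_{\Gamma_K}$ and
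$$\cS_{\rhobar}:=\{s\in\SL_2(k):\ s\rhobar s^{-1}=\eta_s\rhobar\ \text{for some character}\ \eta_s\}.$$
The characters $\eta_s$ have order at most 2, and we view them as characters of $K^\times$. If $\rhobar$ is irreducible then $\cS_{\rhobar}$ is cyclic of order 4 or quaternion of order 8.

\begin{thm}\label{thmB}
Suppose that $\rhobar$ is irreducible. Then $\cS_{\rhobar}$ acts linearly on $\pi_B$, in such a way that $-1$ acts by $(-1)^{d}$ and
$$s\circ g=\eta_s(\det g)\, g\circ s\qquad (s\in\cS_{\rhobar},\ g\in\GL_2(K)).$$
\end{thm}

In particular $\rhobar\otimes\eta\cong\rhobar$ implies $\pi_B\otimes(\eta\circ\det)\cong\pi_B$. This is not formal: the twisted representation is the eigenspace of a twist of $\rbar_B$, which is in general a different global Galois representation.

An element $g$ moves the isotypic components of $\cS_{\rhobar}$ by the character $s\mapsto\eta_s(\det g)$, and every character of $\cS_{\rhobar}/\{\pm1\}$ has this form. We therefore obtain a mod $p$ form of the Labesse--Langlands decomposition.

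\begin{cor}
If $\rhobar$ is irreducible, then $\pi_B\cong\bigoplus_\vartheta\vartheta\boxtimes\pi_\vartheta$ as a representation of $\cS_{\rhobar}\times\SL_2(K)$. Here $\vartheta$ runs over the irreducible representations of $\cS_{\rhobar}$ with $\vartheta(-1)=(-1)^d$, and the $\pi_\vartheta$ are conjugate to each other under $\GL_2(K)$.
\end{cor}

When $\cS_{\rhobar}$ is quaternion, there are thus four summands $\pi_\vartheta$ if $d$ is even, and a single one with multiplicity two if $d$ is odd. For $K=\Q_p$ this multiplicity appears in \cite{Abd}.

\subsection{Strategy}

Our model is Drinfeld's theorem \cite{Dri} that the Whittaker coefficients of a Hecke eigensheaf for $\GL_2$ are the symmetric powers of its eigenvalue. The nontrivial characters of the unipotent subgroup $N\cong K$, with values in perfectoid rings of characteristic $p$, form a perfectoid space $Z$. The quotient $Z/K^\times$ is the space $\Div^d$ of divisors of degree $d$ on the Fargues--Fontaine curve. For a representation $\Pi$ in the cohomology of a Shimura curve, we assemble the top twisted $N$-homology groups into a sheaf $\cD$ on $\Div^d$, from which $\Pi$ can be recovered as a representation of the mirabolic subgroup. The main step (Theorem \ref{thm:sym}) is an isomorphism
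$$\cD\cong r^{(d)}\otimes\cC,$$
where $r^{(d)}$ is the $d$-th symmetric power of the local Galois representation and $\cC$ is pulled back from a point. An element $s\in\cS_{\rhobar}$ then acts on the eigenspace through $s^{\otimes d}$, and a theorem of Pa\v{s}k\={u}nas \cite{Pas} extends the commutation relation to $\GL_2(K)$.

To prove the isomorphism we use the Igusa stack \cite{DHKZ}. It shows that $r_y\otimes\cD_D$ depends only on the divisor $y+D$, up to a contribution of the ordinary locus when $y\in D$. One can therefore exchange $y$ with a point of $D$.

The idea of relating such symmetric powers to mod $p$ representations is not new. For $K=\Q_p$ it is Colmez's description of the mirabolic restriction \cite{Col}. For unramified $K$ and generic $\rhobar$, the symmetric power is matched in \cite{BHHMS3} with a $(\varphi,\cO_K^\times)$-module of $\pi_B$ over one affinoid of $Z$, using the geometry of \cite{Far}. It is studied on all of $Z$ in \cite{local}, in connection with a conjecture of Fargues. The unipotent action on the Igusa variety, and its link with the Kirillov model, come from \cite{CS,How}.

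\subsection{Structure of the paper}

Section \ref{sec:not} fixes notation. Section \ref{sec:rig} proves two rigidity statements for torsion sheaves on the space of divisors, and Section \ref{sec:jac} introduces the sheaf $\cD$. In Section \ref{sec:curve} we construct the exchange maps for unitary Shimura curves. In Section \ref{sec:sym} we determine $\cD$ and define the action of the centralizer. Section \ref{sec:glob} transfers this action to quaternion algebras and definite unitary groups.

\section{Notation}\label{sec:not}

\subsection{Fields and groups}

We keep $p,k,K,d$ as above, let $q$ be the size of the residue field of $K$, and write $\Gamma_L$ for the absolute Galois group of a field $L$. Put $G=\GL_2(K)$ and $P=\left(\begin{smallmatrix}K^\times&K\\0&1\end{smallmatrix}\right)$. We identify the unipotent radical $N$ of $P$ with $K$, and put $N_m=p^{-m}\cO_K$. Representations of these groups are smooth. The endomorphisms of an admissible representation are locally finite, so Fitting's lemma and the Krull--Schmidt theorem hold for admissible representations.

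\subsection{Sheaves}

Sheaves are taken for the v-topology \cite{Sch4} on affinoid perfectoid spaces $S=\Spa(R,R^+)$ over $k$. The letter $C$ denotes a complete algebraically closed nonarchimedean field over $k$, with $\val=-\log|\cdot|$. A geometric point is a map from some $\Spa(C,\cO_C)$. We put
$$\cQ(S):=R/R^{\circ\circ}.$$
This is a sheaf of $\cO^\circ$-modules with no higher cohomology on affinoids, as $\cO$ and $\cO^{\circ\circ}$ have none.

A sheaf is \emph{finitary} if its values do not depend on $R^+$ and it takes cofiltered limits of affinoids to colimits. For such sheaves, the vanishing of a section and the bijectivity of a map can be tested on geometric points.

An $\cO_C$-module $M$ is \emph{firm} if it is torsion and $M\otimes\fm_C=M$. Kernels and cokernels of maps of firm modules are firm. For $M$ firm and $S$ over $C$ we put $\widetilde M(S)=M\otimes_{\cO_C}R^\circ$. This is a finitary sheaf, because the augmented \v{C}ech complexes of $\cO^{\circ\circ}$ are exact and torsion-free. For $M=C/\fm_C$ it is $\cQ$. We use two elementary facts.
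\begin{itemize}
\item[(D1)] A $C$-point $x$ of a perfectoid polydisc over $C$ is the limit of the closed polydiscs around it. Hence a section at $x$ of a finitary sheaf extends to one of them, and a section of $\widetilde M$ is constant near $x$.
\item[(D2)] Let $A$ be the perfection of a reduced affinoid over $C$. A section of $\widetilde M$ on $A$ which vanishes at the points of the Shilov boundary is zero. Indeed, evaluation of $\cO^\circ(A)$ at these points is isometric, so it has torsion-free cokernel.
\end{itemize}

\subsection{Divisors}

We refer to \cite{Far} and \cite[\S\S II.2, VI.1]{FS} for what follows. Let $\cB_j(S)$ be the space of sections of $\cO(j)$ on the Fargues--Fontaine curve of $S$ and $K$. Then
$$Y:=\cB_1\smallsetminus\{0\}=\Spa k(\!(t^{1/p^\infty})\!),$$
where $a\in K^\times$ acts by the Lubin--Tate endomorphism $[a]$, and a uniformizer acts by $t\mapsto t^q$. For $y\in Y(S)$, the quotient $\cB_{1,S}/Ky$ is an affine line over the corresponding untilt of $S$.

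Put $\Div^j=(\cB_j\smallsetminus\{0\})/K^\times$. The sum map $\Sigma:(\Div^1)^j\to\Div^j$ is a proper quasi-pro-\'etale cover, and its geometric fibers are the orbits of the symmetric group $\fS_j$. We have $\Div^1=(\Spd K/\varphi^{\Z})\times\Spd k$. Thus a representation $V$ of a finite quotient of $\Gamma_K$ defines a local system on $\Div^1$, whose pullback along a point $y$ we denote $V_y$. We write $V_{\uy}=V_{y_1}\otimes\dots\otimes V_{y_n}$. The sheaf $V^{(d)}:=(\Sigma_*V_{\uy})^{\fS_d}$ on $\Div^d$ has stalk $\bigotimes_i(V_{y_i}^{\otimes m_i})^{\fS_{m_i}}$ at $\sum m_iy_i$, where the $y_i$ are distinct. If $V$ is finite free over a ring and tensor products are taken over that ring, these stalks are free and commute with change of ring.

The bundle $\cO(d)$ is the pullback of the bundle $\cO(1)$ on the curve of $\Q_p$. The trace of $K/\Q_p$ therefore gives a map $\tr:\cB_d\to1+\cO^{\circ\circ}$. Sending $\xi$ to the character $\psi_\xi(n)=\tr(n\xi)$ identifies $\cB_d$ with the space of continuous homomorphisms $N\to1+\cO^{\circ\circ}$. So $Z:=\cB_d\smallsetminus\{0\}$ is the analytic locus of $k[\![x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]\!]$, where $k[\![N_0]\!]=k[\![x_1,\dots,x_d]\!]$. By \cite{LB} and \cite[Cor.~3.10]{ALB}, every homomorphism $\cB_{1,C}\to1+\cO^{\circ\circ}$ comes from a map of vector bundles. It is thus of the form $g\mapsto\tr(g\xi')$ with $\xi'\in\cB_{d-1}(C)$.

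\section{Two rigidity statements}\label{sec:rig}

\subsection{Maps between local systems}

If a finite quotient of $\Gamma_K$ acts linearly on a firm module $M$, we also write $\widetilde M$ for the corresponding twisted sheaf on $\Div^1_C$.

\begin{lemma}\label{lem:rig}
Let $M,M'$ be two such modules, and let $U\subset\Div^1_C$ be the complement of finitely many $C$-points. Every $\cO^\circ$-linear map $\widetilde M|_U\to\widetilde{M'}|_U$ comes from a unique $\Gamma_K$-equivariant map $M\to M'$.
\end{lemma}

\begin{proof}
By Galois descent we may enlarge $K$ and assume that the actions are trivial. We compare the given map with its fiber at one $C$-point of $U$. As $M$ is torsion and $M=\fm_CM$, it suffices to prove the following: if $f\in\Gamma(U,\widetilde{M'})$ is torsion and vanishes at a $C$-point, then $\fm_Cf=0$.

Put $s=\inf\{\val(b):bf=0\}$, and suppose $s>0$. Pull $f$ back to the punctured open disc $Y_C$. By (D1) it vanishes on a disc $|t-a|\le\delta$ with $\delta<|a|$. The annulus $A_0=\{|a|^q\le|t|\le|a|\}$ surjects onto $\Div^1_C$. Put
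$$A=\{|a|^{2q}\le|t|\le|a|^{1/2},\ |t-a|\ge\delta\}.$$
Its Shilov boundary consists of the Gauss points $x_1,x_2$ of the two circles and the Gauss point $x_3$ of the small disc. For small $\alpha\in\Z[1/p]_{>0}$, a scalar multiple $w$ of $t^\alpha/(t-a)$ satisfies $|w(x_1)|,|w(x_2)|\le1$ and $|w|\ge c>1$ on $A\cap A_0$. Choose $\epsilon\in\Z[1/p]_{>0}$ with $|w|^\epsilon\le e^s$ on $A$, and $b\in C$ with $s<\val(b)<s+\epsilon\log c$. Then $g=bw^\epsilon$ lies in $\cO^\circ(A)$, and $gf$ vanishes at $x_1,x_2,x_3$. Moreover $|g|\ge e^{-s'}$ on $A\cap A_0$ for some $s'<s$.

The section $f$ is defined on $A$ outside a set $\Xi$, which is a finite union of orbits $\cO_K^\times t_0$. Let $u$ run over representatives of $(\cO_K/\fm_K^n)^\times$, and put
$$h_n=\prod_{t_0}\prod_u\big(t-[u](t_0)\big)^{\epsilon_n/q^n},$$
where $\epsilon_n\in\Z[1/p]_{>0}$ satisfies $\epsilon_n\to0$ and $n\epsilon_n\to\infty$. We have $|h_n|\le1$, and $|h_n(x)|\to1$ for $x\notin\Xi$. If $u-u'$ has valuation $j$ in $K$, then $|[u'](t_0)-[u](t_0)|=|t_0|^{q^j}$. It follows that $|h_n|\le|t_0|^{(n-1)\epsilon_n/2}$ on $\cO_K^\times t_0$.

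For large $n$, the section $h_ngf$ therefore vanishes near $\Xi$ and extends by zero to $A$. It is zero by (D2). Letting $n\to\infty$, we see that any $b'$ with $\val(b')>s'$ kills $f$ at every geometric point of $A_0\smallsetminus\Xi$. This contradicts the definition of $s$.
\end{proof}

Let $(\T,\fm)$ be a complete noetherian local $k$-algebra with residue field $k$. Let $r$ be a finite free $\T$-module with an action of $\Gamma_K$, such that each $r/\fm^j$ has finite image and $r/\fm$ is irreducible. By a \emph{$\T$-sheaf} we mean a finitary sheaf of $\fm$-power torsion $\T\otimes_k\cO^\circ$-modules whose restriction to each geometric point has the form $\widetilde M$. Maps of $\T$-sheaves are $\T\otimes_k\cO^\circ$-linear, and tensor products with $r$ are over $\T$.

\begin{cor}\label{cor:rig}
Let $\cM,\cM'$ be $\T$-sheaves on a v-sheaf $T$. Let $U\subset(\Div^1)^n\times T$ be the locus where $z_1,\dots,z_n$ are distinct and avoid finitely many given maps $T\to\Div^1$. Then every map $r_{\uz}\otimes\cM\to r_{\uz}\otimes\cM'$ over $U$ is $1\otimes u$ for a unique $u:\cM\to\cM'$ over $T$.
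\end{cor}

\begin{proof}
By induction we may take $n=1$. Over a geometric point of $T$, Lemma \ref{lem:rig} applied to the $\fm^j$-torsion shows that the map comes from a $\T[\Gamma_K]$-linear map $r\otimes M\to r\otimes M'$. As $\T[\Gamma_K]\to\End_\T(r)$ is onto, this comes from a map $M\to M'$. So the given map is $1\otimes u$ over $U$, and the two pullbacks of $u$ to $U\times_TU$ agree. Hence $u$ descends to $T$.
\end{proof}

\subsection{Extension of characters}

\begin{lemma}\label{lem:char}
Let $y\in Y(C)$, and let $\xi\in\cB_d(C)$ be not divisible by $y$. Let $M$ be firm. Suppose that $\cB_{1,C}$ acts $\cO^\circ$-linearly on $\widetilde M$, with $ny$ acting by $\psi_\xi(n)$ for all $n\in K$. Then $M=0$.
\end{lemma}

\begin{proof}
We first note that a bounded section of $\cQ$ on an affine line over an untilt of $C$ is constant. Indeed, pull it back to the perfect affine line over $C$, and write it as $\sum c_iz^i$ on a disc. Since it is the restriction of a section with the same bound on any larger disc, the terms with $i>0$ vanish in $\cQ$.

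Suppose $M\ne0$. We may assume that $C$ is spherically complete, so that $C/\fm_C$ is an injective cogenerator of $\cO_C$-modules. We can then find $m\in M$ and $\lambda:M\to C/\fm_C$ with $|\lambda(m)|>1$. The section $f(g)=\lambda(gm)$ of $\cQ$ on $\cB_{1,C}$ satisfies $f(g+ny)=\psi_\xi(n)f(g)$, and $1<\sigma:=\sup|f|<\infty$. After enlarging $C$ and translating, we may assume $|f(0)|>\sigma^{3/4}$.

Put $\chi=f/f(0)$, for some lift of $f(0)$ to $C$. It is bounded by $\sigma^{1/4}$. If $\sigma^{-1/2}<|\varpi|<\sigma^{-1/4}$, then the product of two values of $\chi$ is well defined modulo $\varpi\cO^{\circ\circ}$. For a geometric point $h$, the function $g\mapsto\chi(g+h)\chi(-g)$ is bounded and descends to the affine line $\cB_1/Ky$. Hence
$$\chi(g+h)\chi(-g)\equiv\chi(h)\pmod{\varpi\cO^{\circ\circ}}.$$
Taking $h=0$ gives $|\chi|\ge\sigma^{-1/4}$. Then $|\chi|$ is multiplicative and bounded, so $|\chi|=1$. The formula $g\mapsto\lim_n\chi(g/p^n)^{p^n}$ now defines a homomorphism $\cB_{1,C}\to\cO^{\circ\times}$ which sends $ny$ to $\psi_\xi(n)$. It takes values in $1+\cO^{\circ\circ}$, because $\chi\equiv1$ near $0$. So it equals $g\mapsto\tr(g\xi')$ for some $\xi'$, and $\xi=y\xi'$. This is a contradiction.
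\end{proof}

\section{Twisted Jacquet sheaves}\label{sec:jac}

For a smooth $N$-module $V$ we put
$$RJ(V):=\varinjlim_m R\Gamma(N_m,V),$$
where the transition maps are corestrictions, and we write $J^i(V)$ for the cohomology groups. The action of $N$ on these groups is trivial.

Let $V$ be a representation of $P$ over $k$ whose restriction to each $N_m$ is injective. We define a sheaf $\cD=\cD(V)$ on $\cB_d$ by
$$\cD(S,\xi):=J^0\big(V\otimes_k\cQ(S)\otimes\psi_\xi\big).$$
As $V|_{N_m}$ is a direct sum of copies of $C^\infty(N_m,k)$, the sheaf $\cD$ is a filtered colimit of direct sums of copies of $\cQ$. In particular it is finitary, it is acyclic on affinoids, and it satisfies (D2). The matrices $\diag(a,1)$ make it $K^\times$-equivariant, so $\cD|_Z$ descends to $\Div^d$. We write $\cD_D$ for its pullback along a divisor $D$. The group $P$ acts on $R\Gamma(Z,\cD)$, and $n\in N$ acts by multiplication by the function $\xi\mapsto\psi_\xi(-n)$.

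\begin{propn}\label{prop:inv}
There is a functor $\Theta$ from representations of $P$ to themselves with the following properties.
\begin{enumerate}
\item It is exact, and it induces a $K^\times$-equivariant isomorphism $\End_N(V)\cong\End_N(\Theta V)$.
\item If $V$ is as above and $J^0(V)=0$, then $R\Gamma(Z,\cD(V))=\Theta(V)[1-d]$, functorially in $V$.
\end{enumerate}
\end{propn}

\begin{proof}
Cover $Z$ by the affinoids $U_i$ on which $|x_i|$ is maximal. The sections of $\cQ$ on $\bigcap_{i\in I}U_i$ have as a basis the monomials $x^a$, $a\in\Z[1/p]^d$, with $\sum a_j\le0$ and $a_j\ge0$ for $j\notin I$. The usual computation for projective space gives a triangle
$$k\longrightarrow R\Gamma(Z,\cQ)\longrightarrow\Omega[1-d],$$
where $\Omega$ is spanned by the $x^a$ with all $a_j<0$. Those with integral exponents span an injective hull of the trivial representation of $N_0$, and $\Omega$ is compactly induced from it. So $\Omega\cong C_c^\infty(N,k)$ as a representation of $N$.

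Put $\Theta(V)=J^0(V\otimes\Omega)$, with $N$ acting through $V$ and $K^\times$ acting diagonally. Summation over $N/N_m$ identifies $J^0(V\otimes C_c^\infty(N,k))$ with $V$, naturally in the $N$-representation $V$. This gives (1). For (2), apply the exact functor $J^0(V\otimes-)$ to the \v{C}ech complex of $\cQ$.
\end{proof}

\section{Unitary Shimura curves}\label{sec:curve}

\subsection{Setup}\label{sub:setup}

\subsubsection{}
Let $F^+$, $v$ and $B$ be as in Theorem \ref{thmB}. For a CM quadratic extension $L/F^+$, put $\GU_L=(B^\times\times L^\times)/F^{+\times}$. Let $\nU_L$ be the kernel of the similitude character $(b,z)\mapsto\mathrm{Nrd}(b)\mathrm{N}_{L/F^+}(z)$.

In this section and the next, $B$ is split at exactly one infinite place. Let $E_0$ be an imaginary quadratic field in which $p$ splits, and put $E=F^+E_0$. Let $G'\subset\GU_E$ be the $\Q$-group of elements with rational similitude. It carries a Shimura datum of PEL type, whose Shimura varieties are proper curves over $E$ \cite{Car1}. The group $G=\nU_E(F^+_v)$ is a direct factor of $G'(\Q_p)$. Fix a neat level away from $p$ and a place of $E$ above $v$. Let $X$ be the resulting curve over $K$, with infinite level at $p$.

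\subsubsection{}
We use the Hecke algebra generated by the center of $G'(\Q_p)$ and by the spherical operators at almost all primes split in $E_0$. Let $\fm$ be a maximal ideal in the support of $H^1(X_{\overline K},k)$ whose Galois representation is irreducible on $\Gamma_K$. Put $H=H^1(X_{\overline K},k)_\fm$, and let $\T$ be the completed Hecke algebra acting on it.

The cohomology in degrees $0$ and $2$ vanishes at $\fm$. So the integral cohomology is torsion-free at $\fm$, and $H$ is injective over every compact subgroup of $G$. From the cohomology in characteristic $0$ (see \cite{Sai}) and Carayol's lemma one obtains
$$H=r\otimes_\T\Pi,$$
where $r$ is a representation of $\Gamma_E$ on a free $\T$-module of rank 2, and $\Pi$ is a $\T[G'(\Q_p)]$-module; see \cite{Car2} and \cite[\S5]{Sch3}. We put $\cD=\cD(\Pi)$, which is a $\T$-sheaf.

\begin{lemma}\label{lem:ord}
We have $J^0(\Pi)=0$ and $\Pi^{\SL_2(K)}=0$.
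\end{lemma}

\begin{proof}
The group $J^0(\Pi)$ is the colimit of $\Pi^{N_0}$ along the Hecke operator of $\diag(p,1)$. If it is nonzero, this operator has a nonzero eigenvalue at some finite level. If $\Pi^{\SL_2(K)}\ne0$, then $\Pi$ contains a character of $G$, on which the twisted spherical Hecke operator acts by a nonzero multiple of $q+1$. In both cases we can lift the eigenvalue to characteristic $0$. We obtain an eigenform of weight 2 belonging to $\fm$ which is nearly ordinary at $v$. Its Galois representation is reducible on $\Gamma_K$ \cite{Hid}, contrary to our assumption.
\end{proof}

\subsection{The Igusa stack}

\subsubsection{}
Put $\fX=(X^\diamond/\varphi^\Z)\times\Spd k$, which lies over $\Div^1$. By the main theorem of \cite{DHKZ}, $X^\diamond$ is the fiber product over $\mathrm{Bun}_{G'}$ of an Igusa stack and the flag variety $\mathbb{P}^1$, compatibly with Hecke operators. Frobenius acts trivially on the Igusa stack and on $\mathrm{Bun}_{G'}$, so this description passes to $\fX$.

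The flag variety classifies modifications of the trivial bundle at a divisor $y\in\Div^1$. Up to a central cocharacter, they are the inclusions $\cO^2\subset\cE$ of colength one in the factor $G$. The central cocharacter twists by the pushout of $\cO(y)$ along a map $\mathrm{Res}_{K/\Q_p}\mathbb{G}_m\to Z(G')$, and over $Y$ the bundle $\cO(y)$ becomes the constant bundle $\cO(1)$. We undo this twist, trivialize the bundles for the other factors of $G'_{\Q_p}$, and rigidify $\det\cE$. The result is a v-stack $\cI$ over $k$, with a rank 2 bundle $\cE$ and an isomorphism $\det\cE\cong\cO(1)$, such that
\begin{equation}\label{eq:ig}
\fX\times_{\Div^1}Y=\{(i,e_1,e_2):\ i\in\cI,\ e_1,e_2\in H^0(\cE_i),\ y:=e_1\wedge e_2\in Y\}.
\end{equation}
An element of $G$ acts on $(e_1,e_2)$, and rescales the determinant isomorphism so as to fix $y$. Rescaling only the determinant isomorphism gives the action of $K^\times$ through $Y$, up to central elements of $G'(\Q_p)$.

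\subsubsection{}
Let $\cJ$ be the stack of pairs $(i,e_1)$ with $e_1$ nowhere vanishing. Over $\cJ$ we have an extension
\begin{equation}\label{eq:ext}
0\longrightarrow\cO\xrightarrow{\ e_1\ }\cE\xrightarrow{e_1\wedge}\cO(1)\longrightarrow0.
\end{equation}
Let $\fX^\circ$ be the open part of \eqref{eq:ig} where $e_1$ is nowhere vanishing. It is the preimage of $\mathbb{A}^1\subset\mathbb{P}^1$. On it $e_2$ is an arbitrary lift of $y$ in \eqref{eq:ext}, so $\fX^\circ\to\cJ\times Y$ is an $N$-torsor.

On the fiber over $\infty\in\mathbb{P}^1$ we have $e_1=ye_1'$, where $e_1':\cO(1)\to\cE$ satisfies $e_1'\wedge e_2=1$. This fiber is therefore $\Ig\times Y$, where $\Ig$ classifies the triples $(i,e_1',e_2)$. The group $\cB_1$ acts on $\Ig$ by $e_2\mapsto e_2+ge_1'$, and $n\in N$ acts as $ny$. Note that $\cJ$ and $\Ig$ do not depend on $y$.

\subsubsection{}
Suppose that a space $T$ is the union of quasicompact opens $T_m$ with $\overline{T_m}\subset T_{m+1}$. We put $R\Gamma_c(T,-)=\varinjlim R\Gamma_{\overline{T_m}}(T,-)$. Suppose further that $T\to T/N$ is an $N$-torsor, that $T_m$ is $N_m$-stable, and that $T_m/N_m\to T/N$ is an open immersion. Let $\mathcal{F}$ be a sheaf on $T/N$ whose pullback to $T$ is $\cQ$. By excision and Shapiro's lemma, its cohomology with supports in the closure of $T_m/N_m$ is $R\Gamma(N_m,R\Gamma_{\overline{T_m}}(T,\mathcal{F}))$, and the transition maps are corestrictions. Thus
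\begin{equation}\label{eq:cs}
R\Gamma_c(T/N,\mathcal{F})=RJ\big(R\Gamma_c(T,\mathcal{F})\big).
\end{equation}

\subsection{The exchange maps}

\begin{propn}\label{prop:ex}
After twisting $r|_{\Gamma_K}$ by a character with values in $\T^\times$, the following hold.
\begin{enumerate}
\item On the locus of $(z,y,D)\in\Div^1\times\Div^1\times\Div^{d-1}$ with $z\notin y+D$, there is a map of $\T$-sheaves
$$e:r_z\otimes\cD_{y+D}\longrightarrow r_y\otimes\cD_{z+D}.$$
It is an isomorphism where $y\notin D$.
\item There is a character $\delta:\Gamma_K\to\T^\times$ with the following property. For every $D'\in\Div^{d-1}(C)$ there are a firm module $M$ with trivial Galois action and an $\cO^\circ$-linear map
$$\partial:\delta_y\otimes r_y\otimes\cD_{y+D'}\longrightarrow\widetilde M$$
of sheaves in the variable $y\in\Div^1_C$. If $D'=z+D''$ and $y$ is a $C$-point with $z\notin y+D''$, then the kernel of $\partial$ at $y$ is $\delta_y$ tensored with the image of $e:r_z\otimes\cD_{2y+D''}\to r_y\otimes\cD_{y+D'}$.
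\end{enumerate}
\end{propn}

\begin{proof}
It is enough to construct these maps, naturally, over strictly totally disconnected spaces $S$.

\emph{Step 1: an exact sequence.} Let $y\in Y(S)$, and let $\fX_y$ be the fiber of \eqref{eq:ig}. The primitive comparison theorem \cite{Sch1} and flat base change give $R\Gamma(\fX_y,\cQ)_\fm=r_y\otimes\Pi\otimes\cQ(S)[-1]$. The point $\infty$ has a basis of neighborhoods with affinoid perfectoid preimage \cite[Thm.~IV.1.1]{Sch2}. So $\Ig_S$ is affinoid perfectoid; put $I=\cQ(\Ig_S)_\fm$. It follows that $R\Gamma_c(\fX_y^\circ,\cQ)_\fm$ is concentrated in degree 1, and that
\begin{equation}\label{eq:ses}
0\longrightarrow I\longrightarrow H^1_c(\fX_y^\circ,\cQ)_\fm\longrightarrow r_y\otimes\Pi\otimes\cQ(S)\longrightarrow0
\end{equation}
is exact.

Let $\omega\in\cB_{d+1}(S)=\Hom(\cO(-1),\cO(d))$. The splittings of \eqref{eq:ext} form a torsor under $\cO(-1)$ on the curve. Push it out along $\omega$, take global sections, and push out along $\tr$. This gives a torsor under $1+\cO^{\circ\circ}$ on $\cJ_S$. Let $\cQ_\omega$ be the corresponding twist of $\cQ$, and put $\cW_\omega=H^1_c(\cJ_S,\cQ_\omega)_\fm$.

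If $\omega=y\xi$, then this torsor is the pushout of the $N$-torsor $\fX_y^\circ$ along $\psi_\xi$. We apply \eqref{eq:cs}, taking for $T_m$ the preimage of the disc of radius $|p|^{-m}$ in $\mathbb{A}^1$. It gives $\cW_{y\xi}=J^0(H^1_c(\fX_y^\circ,\cQ)_\fm\otimes\psi_\xi)$. So \eqref{eq:ses} yields an exact sequence
\begin{equation}\label{eq:les}
J^0(I\otimes\psi_\xi)\longrightarrow\cW_{y\xi}\xrightarrow{\ c_y\ }r_y\otimes\cD_\xi\xrightarrow{\ \partial\ }J^1(I\otimes\psi_\xi).
\end{equation}

\emph{Step 2: the map $e$.} Suppose that $y$ does not divide $\xi$ at any point of $S$. We claim that all $J^i(I\otimes\psi_\xi)$ vanish. These groups commute with limits in $S$, so we may assume that $S$ is a geometric point. Each of them is then a firm module $M$, and its formation commutes with base change. The group $\cB_1$ acts on $\widetilde M$ through $I$, and $ny$ acts by $\psi_\xi(-n)$. The claim follows from Lemma \ref{lem:char}. So $c_y$ is an isomorphism in this case. For $\omega=zy\xi'$ we put $e=c_y\circ c_z^{-1}$.

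It remains to descend $e$ to divisors. Let $(a,b)\in(K^\times)^2$ act on \eqref{eq:ig} by $(e_1,e_2)\mapsto(ae_1,be_2)$, and by $a^{-1}$ on the determinant isomorphism. It sends $(y,\xi,\omega)$ to $(by,ab^{-1}\xi,a\omega)$, and it acts on $\cJ$ through $a$ alone. As $\diag(a,b)=b\cdot\diag(ab^{-1},1)$, its action on $r_y\otimes\cD_\xi$ is the natural one, multiplied by a central element depending only on $b$. The center acts through $\T^\times$, so we can absorb this factor into a twist of $r$. Then $e$ is equivariant for the separate rescalings of $z$, $y$ and $\xi'$. This proves (1).

\emph{Step 3: the target of $\partial$.} Let $\xi=y\xi'$, where $\xi'\in\cB_{d-1}(C)$ has divisor $D'$. Then $\psi_\xi$ is the restriction to $Ky$ of the character $\psi'(g)=\tr(g\xi')$ of $\cB_1$. Put $I'=I\otimes\psi'$, and write $J_y$ for the functor $J$ formed with the subgroup $Ky$. We claim that for $y,y'\in Y(S)$ there is a natural isomorphism
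\begin{equation}\label{eq:const}
J^1_y(I')\otimes k(-1)_{y'}\cong J^1_{y'}(I')\otimes k(-1)_y,
\end{equation}
which depends only on $Ky$ and $Ky'$.

Let $T=\{(i_1,i_2,g)\in\Ig_S\times_S\Ig_S\times\cB_1:i_2=gi_1\}$. It has an action of $\cB_1\times\cB_1$, and each projection identifies it with $\Ig_S\times\cB_1$. Let $\cQ'$ be the sheaf $\cQ$ on $T$, with the action twisted by $\psi'$ on the first factor. Multiplication by the function $\psi'(g)$ shows that we could equally twist on the second factor. The complex $V=R\Gamma_c(T,\cQ')$ is concentrated in degree 1, as $\cB_1$ is a perfectoid open disc. By \eqref{eq:cs} and primitive comparison for $\mathbb{P}^1$,
$$RJ_{y'}(V)=R\Gamma_c(\Ig_S\times\cB_1/Ky',\cQ')=I'\otimes k(-1)_{y'}[-2].$$
This is equivariant for the first copy of $\cB_1$, since translations act trivially on $H^2_c$ of the affine line. So the left side of \eqref{eq:const} is $H^3(RJ_yRJ_{y'}V)$. By symmetry, so is the right side.

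Now fix a $C$-point $y'$. Then \eqref{eq:const} identifies the target of $\partial$ with $\widetilde M\otimes k(-1)_y$, for a firm module $M$. The map $e_1\mapsto ae_1$ multiplies $y$ and $\xi$ by $a$, and it acts trivially on $\Ig$. It differs from an element of the torus of Step 2 by a central element. Hence $\partial$ descends to $\Div^1_C$ after twisting its source by a character $\delta$, in which we include the Tate twist. The description of the kernel is the exactness of \eqref{eq:les}.
\end{proof}

\section{Symmetric powers}\label{sec:sym}

We keep the setting of Section \ref{sec:curve}, with $r$ twisted as in Proposition \ref{prop:ex}. In this section $\rhobar$ denotes the representation $r/\fm$ of $\Gamma_K$.

\subsection{The structure of $\cD$}

\begin{thm}\label{thm:sym}
There are a $\T$-sheaf $\cC$ on $\Spd k$ and an isomorphism $\cD\cong r^{(d)}\otimes\cC$ on $\Div^d$. Every $\T[P]$-linear endomorphism of $\Pi$ acts on $\cD$ through an endomorphism of $\cC$.
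\end{thm}

\begin{proof}
Write $\cD_{\uy}=\cD_{y_1+\dots+y_d}$, and let $\Conf\subset(\Div^1)^d$ be the locus of distinct points.

\emph{Step 1: the sheaf $\cC$.} Let $\uz\in\Conf$ be disjoint from $\uy$. Using $e$ to replace $y_i$ by $z_i$ for $i=1,\dots,d$, we get a map
$$\varepsilon:r_{\uz}\otimes\cD_{\uy}\longrightarrow r_{\uy}\otimes\cD_{\uz},$$
which is an isomorphism if $\uy\in\Conf$. On that locus, transport the action of $\End_\T(r_{\uz})$ from the source to the target. By Corollary \ref{cor:rig} in the variables $\uy$, it comes from an action on $\cD_{\uz}$. Hence $\cD_{\uz}=r_{\uz}\otimes\cC_{\uz}$ for a $\T$-sheaf $\cC$ on $\Conf$, and $\varepsilon$ comes from an isomorphism $\cD_{\uy}\cong r_{\uy}\otimes\cC_{\uz}$.

Compare these isomorphisms for two tuples $\uz,\uz'$, and apply Corollary \ref{cor:rig} in $\uy$ again. We get isomorphisms $\cC_{\uz}\cong\cC_{\uz'}$ over $\Conf\times\Conf$ which satisfy the cocycle condition. So $\cC$ descends to $\Spd k$. Finally, Corollary \ref{cor:rig} in the variables $\uz$ shows that $\varepsilon=1\otimes\alpha$, for a map
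$$\alpha:\cD_{\uy}\longrightarrow r_{\uy}\otimes\cC$$
defined on all of $(\Div^1)^d$. It is an isomorphism over $\Conf$.

\emph{Step 2: injectivity.} An element of the kernel of $\alpha$ at a $C$-point extends to a section of the kernel on a small polydisc in $Y^d_C$. The Gauss point of this polydisc lies over $\Conf$, so the section vanishes there. It is zero by (D2). In particular we may assume $\cC\ne0$.

\emph{Step 3: symmetries.} By (D1), two maps from a finitary sheaf to $r_{\uy}\otimes\cC$ are equal if they agree where the points are distinct. Together with Corollary \ref{cor:rig}, this has two consequences. First, $\fS_d$ acts on $\cC$ in such a way that $\alpha$ is equivariant. Second, there is an automorphism $u$ of $\cC$ such that
\begin{equation}\label{eq:u}
(1\otimes\alpha_{(z,y_2,\dots,y_d)})\circ e=(1\otimes u)\circ(1\otimes\alpha_{(y_1,y_2,\dots,y_d)}),
\end{equation}
as maps to $r_z\otimes r_{\uy}\otimes\cC$, wherever $e$ is defined.

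\emph{Step 4: the action of $\fS_d$ on $\cC$ is trivial.} We may assume $d\ge2$. Fix distinct $C$-points $z,y_3,\dots,y_d$, and put $D''=y_3+\dots+y_d$ and $D'=z+D''$. For $y\notin D'$, the source of $\partial$ is
\begin{equation}\label{eq:src}
(\delta\otimes r\otimes r)_y\otimes\big(r_z\otimes r^{(d-2)}_{D''}\otimes\cC\big).
\end{equation}
By Lemma \ref{lem:rig}, $\partial$ factors through the $\Gamma_K$-coinvariants of $\delta\otimes r\otimes r$.

Let $\tau=(12)$, and let $\cC^\pm$ be its eigensheaves. The image of $\alpha$ at $(y,y,y_3,\dots,y_d)$ is fixed by $\tau$. By \eqref{eq:u} and Proposition \ref{prop:ex}(2), $\partial\circ u$ is therefore injective on the summand of \eqref{eq:src} corresponding to
$$(\textstyle\bigwedge^2r\otimes\cC^+)\oplus(\Sym^2r\otimes\cC^-).$$
So $\Gamma_K$ acts trivially on this summand. We look at its $\fm$-torsion. As $\Sym^2\rhobar$ is not scalar, we find that $\cC^-=0$, and then that $\delta\equiv\det\rhobar^{-1}$ modulo $\fm$. Hence $\fS_d$ acts trivially on $\cC$, and $\alpha$ descends to an injection $\cD\to r^{(d)}\otimes\cC$.

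Since $\rhobar$ is irreducible and $p$ is odd, $\mathrm{ad}^0\rhobar$ has no coinvariants. Nakayama's lemma now gives
\begin{equation}\label{eq:coinv}
(\delta\otimes\Sym^2r)_{\Gamma_K}=0.
\end{equation}

\emph{Step 5: surjectivity.} We prove surjectivity at a geometric point $D\in\Div^d(C)$ by descending induction on the size of its support. The case of $d$ distinct points is known. Otherwise write $D=2y_0+D''$, choose $z\notin D$, and put $D'=z+D''$. The induction hypothesis applies to $y+D'$, both for $y=y_0$ and for $y\notin D'$. In the latter range the source of $\partial$ is again \eqref{eq:src}. By Lemma \ref{lem:rig} and \eqref{eq:coinv}, $\partial$ kills the tensors there which are symmetric in the two factors $r_y$.

Let $x\in r_z\otimes r^{(d)}_D\otimes\cC(C)$. We may view $x$ as an element of $r_{y_0}\otimes r^{(d)}_{y_0+D'}\otimes\cC(C)=r_{y_0}\otimes\cD_{y_0+D'}$. Extend it to a section of $r_y\otimes\cD_{y+D'}$ on a small disc around $y_0$. By (D1), its images under $\alpha$ and under $\partial$ are constant on a smaller disc. The first image is thus symmetric in the two factors $r_y$, so the second vanishes at the nearby points $y\notin D'$. Hence $\partial x=0$, and $x$ lies in the image of $e$. As $u$ is an automorphism, \eqref{eq:u} shows that $\alpha$ is onto at $D$.

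The last assertion of the theorem holds over $\Conf$ by Corollary \ref{cor:rig}, and then everywhere as in Step 3.
\end{proof}

\subsection{The action of the centralizer}

\begin{lemma}\label{lem:borel}
Let $\pi$ and $\pi'$ be representations of $G$ with the same central character. Suppose that $\pi$ is a union of admissible subrepresentations and that $\pi'^{\SL_2(K)}=0$. Then every $P$-equivariant map $\phi:\pi\to\pi'$ is $G$-equivariant.
\end{lemma}

\begin{proof}
Let $\pi_0$ be the largest subrepresentation on which $\phi$ is $G$-equivariant. If $\pi_0\ne\pi$, choose $\pi_1\supset\pi_0$ with $\sigma=\pi_1/\pi_0$ irreducible. Pushing out along $\phi|_{\pi_0}$ gives an extension $0\to\pi'\to V\to\sigma\to0$, and $\phi$ provides a Borel-equivariant section $\sigma\to V$.

By \cite[Thm.~1.1]{Pas}, this section is $G$-equivariant unless $\sigma$ is a twist of the Steinberg representation. In that case, by the same theorem, it is the restriction of a $G$-map to $V$ from the principal series with quotient $\sigma$. As $V^{\SL_2(K)}=0$, this map factors through $\sigma$. So $\phi$ is $G$-equivariant on $\pi_1$ in both cases, which is a contradiction.
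\end{proof}

\begin{thm}\label{thm:curve}
The group $\cS_{\rhobar}$ acts on $\pi_X:=\Pi[\fm]$ with the properties of Theorem \ref{thmB}. This action commutes with every $\T[P]$-linear endomorphism of $\Pi$.
\end{thm}

\begin{proof}
Let $F_\bullet\to k$ be a resolution by finite free $\T$-modules. By Proposition \ref{prop:inv} and Lemma \ref{lem:ord},
$$\Theta(\pi_X)=H^{d-1}\big(Z,\Hom_\T(F_\bullet,\cD)\big).$$
The sheaf $\cC$ is a comodule over the continuous dual $\T^\vee$. Let $\cC\to\cC^\bullet$ be its cobar resolution. The terms have the form $\T^\vee\otimes_k(-)$, so $\cC^\bullet[\fm]\to\Hom_\T(F_\bullet,\cC^\bullet)$ is a quasi-isomorphism. As $r^{(d)}$ is $\T$-flat, Theorem \ref{thm:sym} gives a $P$-equivariant isomorphism
\begin{equation}\label{eq:model}
\Theta(\pi_X)\cong H^{d-1}\big(Z,\ \rhobar^{(d)}\otimes_k\cC^\bullet[\fm]\big).
\end{equation}

An element $s\in\cS_{\rhobar}$ is an isomorphism of local systems $\rhobar\to\rhobar\otimes\eta_s$. By Lubin--Tate theory, $\eta_s$ is canonically trivial over $Y$. So $\cS_{\rhobar}$ acts on the pullback of $\rhobar$ to $Y$, with $s\circ a=\eta_s(a)\,a\circ s$ for $a\in K^\times$. The automorphism $s^{\otimes d}$ over $Y^d$ commutes with $\fS_d$ and with the kernel of the product map $(K^\times)^d\to K^\times$. Together these groups act transitively on the geometric fibers of $Y^d\to Z$. Hence $s^{\otimes d}$ descends to $\rhobar^{(d)}|_Z$, where it satisfies the same relation with $K^\times$. The element $-1$ acts by $(-1)^d$.

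By \eqref{eq:model} we get an action on $\Theta(\pi_X)$. It commutes with $N$, which acts through $\cO^\circ(Z)$, and with the endomorphisms coming from $\cC$. By Proposition \ref{prop:inv}(1) it comes from an action on $\pi_X$ with $s\circ g=\eta_s(\det g)\,g\circ s$ for $g\in P$. Lemmas \ref{lem:ord} and \ref{lem:borel} extend this relation to $G$.
\end{proof}

\section{Global applications}\label{sec:glob}

\subsection{Hecke eigenspaces}\label{sub:eigen}

We again allow $B$ to be definite. For $\mathsf{H}=B^\times$, $\GU_L$, $\nU_L$ or $G'$, let $X_{\mathsf{H}}$ be the limit over all levels of the associated finite sets (if $B$ is definite) or Riemann surfaces (if not). Let $\cA(\mathsf{H})$ be $H^0(X_{\mathsf{H}},k)$ in the first case and $H^1(X_{\mathsf{H}},k)$ in the second.

For an irreducible $\rbar_B:\Gamma_{F^+}\to\GL_2(k)$, let $\cA(B^\times)[\rbar_B]$ be the subspace on which the Hecke operators at almost all places act through the eigenvalues attached to $\rbar_B$. The Hecke algebra at $\rbar_B$ is generated by the traces of a Galois representation \cite{Car2}, so the finite set of omitted places is irrelevant. The center acts on this subspace by a character $\zeta$.

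Let $\sfK^v=\prod_{w\ne v}\sfK_w$, where $\sfK_w\subset B_w^\times$ is open and compact modulo the center, and equals $\GL_2(\cO_w)$ for almost all $w$. Let $\sigma$ be a finite-dimensional smooth representation of $\sfK^v$. If $B$ is definite we put
$$\pi_B:=\Hom_{\sfK^v}\big(\sigma,\cA(B^\times)[\rbar_B]\big).$$
If $B$ is indefinite, the right side is the tensor product of a twist of $\rbar_B$ with a representation of $G$, and we call the latter $\pi_B$.

\subsection{Transfer}

Let $\chi$ be a smooth character of $\A_{L,f}^\times/L^\times$ extending $\zeta$. We let $(b,z)\in\GU_L(\A_f)$ act on $\cA(B^\times)[\rbar_B]$ by $\chi(z)b$. This gives a system of Hecke eigenvalues for $\nU_L$ at almost all places split in $L$. Let $\cA(\nU_L)[\rbar_B,\chi]$ be its eigenspace. The next lemma adapts the restriction arguments of \cite{LL}.

\begin{lemma}\label{lem:tr}
If $\rbar_B|_{\Gamma_L}$ is irreducible, there is a $\nU_L(\A_f)$-equivariant isomorphism
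$$\cA(B^\times)[\rbar_B]\cong\cA(\nU_L)[\rbar_B,\chi].$$
Every eigensystem in $\cA(\nU_L)$ with irreducible Galois representation comes from such a pair $(\rbar_B,\chi)$.
\end{lemma}

\begin{proof}
The profinite group $\Delta=\A_{L,f}^\times/\overline{L^\times}$ acts on $X_{\GU_L}$. It contains the corresponding groups $\Delta_B$ and $\Delta_\nU$ for the centers of $B^\times$ and $\nU_L$. We have $X_{\GU_L}=X_{B^\times}\times^{\Delta_B}\Delta$, so the central eigenspaces $\cA(\GU_L)^\chi$ and $\cA(B^\times)^\zeta$ are equal.

Let $\epsilon:X_{\GU_L}\to\{\pm1\}$ be the quadratic character of $L/F^+$ composed with the similitude. By the Hasse norm theorem, the locus $\epsilon=1$ is $X_{\nU_L}\times^{\Delta_\nU}\Delta$. So $\cA(\nU_L)^\chi$ is the part of $\cA(B^\times)^\zeta$ supported on $\epsilon=1$. The group $\Delta_\nU$ is topologically generated by elements at split places, so it acts by a character on any eigenspace for $\nU_L$. Extending this character to $\Delta$ gives the last assertion.

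Multiplication by $\epsilon$ exchanges the generalized eigenspaces of the two extensions of $\rbar_B|_{\Gamma_L}$ to $\Gamma_{F^+}$, and these extensions are not isomorphic. Hence restriction identifies the generalized $\rbar_B$-eigenspace of $\cA(B^\times)^\zeta$ with the corresponding generalized eigenspace of $\cA(\nU_L)^\chi$. Since $p$ is odd, a deformation of $\rbar_B$ is determined by its restriction to $\Gamma_L$. So the Hecke algebra at $\rbar_B$ is generated by the operators at split places, and the eigenspaces themselves correspond.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

We may assume $\pi_B\ne0$. Twisting $\pi_B$ or $\rhobar$ by a character does not affect the statement.

\subsubsection{The indefinite case}
Choose $E_0$ split at $2p$ and below every place where $F^+$, $B$, $\sfK^v$ or $\sigma$ is ramified. At these places we have $\nU_E(F^+_w)\cong B_w^\times$. At any other place, $\nU_E(F^+_w)\cap\GL_2(\cO_w)\cO_{E,w}^\times$ acts, up to a character, through the matrices in $\GL_2(\cO_w)$ whose determinant is a norm. They have the same invariants in $\cA(B^\times)[\rbar_B]$ as $\GL_2(\cO_w)$, because no twist of $\rbar_B$ by a character ramified at $w$ is unramified at $w$. By Lemma \ref{lem:tr} we therefore have, up to twist,
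$$\pi_B^{\oplus2}\cong\Hom_{\sfK'}\big(\sigma',\cA(\nU_E)[\rbar_B,\chi]\big)$$
for a suitable open subgroup $\sfK'\subset\nU_E(\A_f^v)$ and representation $\sigma'$.

The first part of the proof of Lemma \ref{lem:tr} also applies to $\nU_E\subset G'$, with the central torus $E_0^\times$. It identifies $\cA(\nU_E)[\rbar_B,\chi]$ with $\mathbf{e}\,\cA(G')[\fm]$ for a maximal ideal $\fm$. Here $\mathbf{e}$ is the characteristic function of the locus where the character of $E_0/\Q$ is trivial on the similitude. The Galois representation of $\fm$ is a twist of $\rbar_B|_{\Gamma_E}$.

Choose a small level away from $p$ which is normalized by $\sfK'$. Then $\mathbf{e}$ and $\sfK'$ commute with $\Gamma_E$, with $G$ and with $\T$, so they act on $\Pi$. By Theorem \ref{thm:curve}, $\cS_{\rhobar}$ acts on $\pi'=\Hom_{\sfK'}(\sigma',\mathbf{e}\pi_X)$ in the required way. Up to twist $\pi_B^{\oplus2}\cong\pi'^{\oplus2}$, and so $\pi_B\cong\pi'$ by the Krull--Schmidt theorem.

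\subsubsection{The definite case}
We reduce to the previous case by level raising, following \cite{Rib,BD}. The maps below are equivariant away from $\ell$. So we may pass to a small compact normal subgroup of $\sfK^v$ and take $\sigma$ trivial. Choose a place $\ell\nmid p$ at which all the data are unramified, and whose Frobenius acts like a complex conjugation on $\rbar_B$ and on $\mu_p$. Then $\mathrm{N}\ell\equiv-1$ modulo $p$, and $\rbar_B(\mathrm{Frob}_\ell)$ has trace zero. Let $B'$ be obtained from $B$ by changing the invariants at $\ell$ and at one infinite place.

We take infinite level at $v$ and localize at $\rbar_B$. Let $A_0$ and $A_1$ be the spaces of forms on $B$ with maximal and Iwahori level at $\ell$. Let $H'$ be the cohomology of the Shimura curve of $B'$ with maximal level at $\ell$. The degeneracy map $\iota:A_0^2\to A_1$ is injective by strong approximation. Let $\iota^*$ be its transpose. The \v{C}erednik--Drinfeld uniformization (see \cite{BZ,Raj}) gives an exact sequence
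$$0\longrightarrow\operatorname{coker}\iota\longrightarrow H'\longrightarrow(\ker\iota^*)(-1)\longrightarrow0.$$
The monodromy operator is the natural map $\ker\iota^*\to\operatorname{coker}\iota$. Frobenius acts on the dual graph as a generator $\theta$ of $B_\ell'^\times/\cO_{B'_\ell}^\times$. So $\Phi=\theta^{-1}\mathrm{Frob}_\ell$ is $1$ on the submodule and $-1$ on the quotient. In particular $H'[\rbar_B]^{\Phi=-1}\cong(\ker\iota^*)[\rbar_B]$.

The Galois module $H'[\rbar_B]$ is unramified at $\ell$. Hence monodromy kills $(\ker\iota^*)[\rbar_B]$, which therefore lies in $\iota(A_0[\rbar_B]^2)$. Conversely, the entries of $\iota^*\iota$ are multiples of $\mathrm{N}\ell+1$ or of $T_\ell$, and they vanish on $A_0[\rbar_B]=\pi_B$. Thus
$$H'[\rbar_B]^{\Phi=-1}\cong\pi_B\oplus\pi_B,$$
and $\theta$ exchanges the two summands. Take an eigenspace of $\theta$. The eigenvalues of $\rbar_B(\mathrm{Frob}_\ell)$ are distinct, so we find $\pi_B\cong\pi_{B'}$, where $\pi_{B'}$ is formed with $\sfK_\ell=B_\ell'^\times$ and an unramified character of this group. This completes the proof. \qed

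\subsection{Unitary groups}

A definite unitary group of rank 2 for a CM extension $F/F^+$ has the form $\nU_F$ for a definite $B$. Suppose that $v$ does not split in $F$ and that the group is quasi-split at $v$. Then $B$ is split at $v$, and $\GU_{1,1}(K)=G\cdot F_v^\times$. Let $\eta$ be the quadratic character of $F_v/K$, and put $G^+=\ker(\eta\circ\det)$. The groups $\nU_{1,1}(K)$ and $G^+$ have the same image in $\PGL_2(K)$.

\begin{thm}\label{thm:unitary}
Let $\pi=\Hom_{\sfK^v}(\sigma,\cA(\nU_F)[\rbar_B,\chi])$, where $\sfK^v=\prod_{w\neq v}\sfK_w\subset\nU_F(\A_f^v)$ is compact open and $\sigma$ is a finite-dimensional smooth representation of it. Suppose that $\rbar_B|_{\Gamma_F}$ and $\rhobar$ are irreducible, and that $\rhobar\otimes\eta\cong\rhobar$. Then the action of $\nU_{1,1}(K)$ on $\pi$ extends to $\GU_{1,1}(K)$. Moreover $\pi=\pi^+\oplus\pi^-$, where the summands are stable under $\nU_{1,1}(K)$ and are exchanged by every element of $G\smallsetminus G^+$.
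\end{thm}

\begin{proof}
By Lemma \ref{lem:tr} we have $\pi\cong\pi_B$ for a suitable level and weight, with $F_v^\times$ acting through $\chi$. Choose $s\in\cS_{\rhobar}$ with $\eta_s=\eta$. Then $s^2=-1$, so the square of $s$ acts on $\pi_B$ by a scalar. Let $\pi^\pm$ be the two eigenspaces of $s$.
\end{proof}

The condition $\rhobar\otimes\eta\cong\rhobar$ is automatic when $v$ is inert, as every irreducible $\rhobar$ is induced from the unramified quadratic extension.

For the irreducibility of the summands we use the following result; see \cite[Thm.~3.105(i)]{BHHMS2} and \cite[Thm.~1.1.1(i)]{BHHMS4}. Its proof is local, and rests on properties which are established for definite and indefinite $B$ in \cite[\S8]{BHHMS1} and \cite[Thm.~8.2]{HW}.

\begin{thm}[Breuil--Herzig--Hu--Morra--Schraen]\label{thm:bhhms}
Suppose that $p$ is unramified in $F^+$, that $B$ is split above $p$, and that $\sigma$ is a product of Serre weights at the places $w\mid p$, $w\ne v$. Assume:
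\begin{itemize}
\item $\rbar_B|_{\Gamma_{F^+(\mu_p)}}$ is irreducible;
\item the framed deformation ring of $\rbar_B$ is formally smooth at each $w\nmid p$ where $B$, $\rbar_B$ or the level is ramified;
\item $\rbar_B$ is generic above $p$, and $\rhobar$ is irreducible and $\max\{12,2d+1\}$-generic in the sense of \cite{BHHMS4};
\item the $\GL_2(\cO_K)$-socle of $\pi_B$ is nonzero and multiplicity free.
\end{itemize}
Then $\pi_B$ is irreducible and supersingular.
\end{thm}

These references and \cite{KM} impose Iwahori-type level and a Hecke eigenvalue at an auxiliary place, where all lifts are unramified and Frobenius has distinct eigenvalues. Stabilization identifies the resulting eigenspace with the one of hyperspecial level, so we ignore this place.

\begin{proof}[Proof of Theorem \ref{thmA}]
By Lemma \ref{lem:tr}, the eigensystem of $\rbar$ comes from a pair $(\rbar_B,\chi)$, where $B$ is split at all finite places. The projective representations attached to $\rbar$ and $\rbar_B$ agree on $\Gamma_F$. Their common image on $\Gamma_F$ contains $\PGL_2(\mathbb{F}_p)$, which has trivial centralizer, so they agree on $\Gamma_{F^+}$. Hence $\rhobar$ is irreducible, and (1) follows from Theorem \ref{thm:unitary}.

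For (2) we first adjust $\chi$. At $w\nmid p$ its restriction to the units is $\lambda_w\circ\mathrm{N}_{F/F^+}$, for a character $\lambda_w$ of $\cO_w^\times$ of order prime to $p$. Call $w$ \emph{good} if $\mathrm{N}w\not\equiv1$ modulo $p$ and the ratio of the eigenvalues of the projective Frobenius is not $\mathrm{N}w^{\pm1}$. The framed deformation ring at a good place is formally smooth. By the assumption on the image of $\rbar$, there are good places with any prescribed Frobenius in a given solvable extension unramified at $p$. So the auxiliary primes in Chevalley's congruence subgroup theorem for units, applied to an exponent prime to $p$, can be taken to be good. It follows that some global character $\lambda$ of $F^+$ restricts to $\lambda_w$ at every $w\nmid p$ which is not good. Dividing $\chi$ by $\lambda\circ\mathrm{N}_{F/F^+}$, we may assume that $\lambda_w=1$ unless $w$ is good.

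Now $\pi(\rbar)\cong\pi_B$, where the level at $w\nmid p$ is the kernel of $\lambda_w\circ\det$ on $\GL_2(\cO_w)$. The socle of $\pi_B$ is multiplicity free, because the invariants of $\pi(\rbar)$ under the first congruence subgroup are the representation $D_0$ of \cite[Thm.~1.2]{KM}. A parameter which is $(n+2)$-generic in the sense of \cite{KM} is $n$-generic in the sense of \cite{BHHMS4}. So Theorem \ref{thm:bhhms} applies, and $\pi_B=\mathrm{Ind}_{G^+}^G\pi^\pm$ is irreducible and supersingular.

Hence $\pi^+$ and $\pi^-$ are irreducible. They are not isomorphic, since
$$\End_{G^+}(\pi_B)=\End_G(\pi_B)\oplus\Hom_G\big(\pi_B,\pi_B\otimes(\eta\circ\det)\big)$$
has dimension 2. Finally, every principal series of $\nU_{1,1}(K)$ comes from one of $G$. If $\pi^\pm$ were a subquotient of such a representation, then inducing from $G^+$ would make $\pi_B$ a subquotient of a principal series of $G$. So $\pi^\pm$ is supercuspidal, and therefore supersingular by \cite{AHHV}.
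\end{proof}

\end{document}
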